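\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\A}{\mathbf{A}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Shock-free transonic flows past a bulge for the two-dimensional steady full Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of Courant and Friedrichs on transonic flow through an infinite duct with a bulge, for the full Euler equations. Take any subsonic inflow whose Mach number has negative derivative across the duct, and any slender bulge below the choking height. We construct a classical flow in the whole duct, subsonic at both ends, which has bounded supersonic regions on the bulge as soon as the bulge exceeds an explicit height. The wall has to be corrected near the downstream sonic points, by an amount smaller than any prescribed power of the slenderness. We also prove that a correction is unavoidable. A generic smooth bulge, slender or not, carries no $C^2$ flow with a regular supersonic pocket, whatever the vorticity and entropy of the flow. This is a version of Morawetz's non-existence theorem for rotational flows.
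\end{abstract}

\begin{quote}
{\bf Keywords:} full Euler equations, transonic flow, supersonic pocket, sonic curve, mixed type equations, multiplier method.

{\bf AMS subject classification:} 35M32, 35Q31, 76H05.
\end{quote}

\section{Introduction}

Courant and Friedrichs \cite{CF} consider a gas moving through an infinite duct whose walls are straight apart from an inward bulge. When the entrance Mach number is close enough to one, a bounded pocket of supersonic flow is expected on the bulge, with subsonic flow all around it. One would like to know whether such a flow can be free of shocks, and if so, for which bulges.

Most work on this question concerns potential flow. Frankl \cite{Fr} argued that shock-free flows are exceptional. Morawetz \cite{M1} proved that they do not survive a perturbation of the profile on a short arc under the pocket; see also \cite{An,Be,Co}. Special shock-free profiles are obtained by the hodograph method \cite{BGK}, or numerically by redesigning the wall under the pocket \cite{So}. Kuz'min \cite{Ku} studied perturbations of a given smooth flow, with the slip condition replaced by an oblique condition on part of the wall. For weak solutions of the potential equation we refer to \cite{M2,CSW,CGS}.

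Less is known in the presence of vorticity and entropy. Subsonic flows in infinite ducts were constructed in \cite{XX,CDX}. The smooth transonic flows of \cite{WX,WeX,WXY}, obtained for several models, pass through the sonic speed only once along a streamline. As a step towards the duct problem, Hu and Li \cite{HL1} constructed classical solutions of the full Euler equations on the supersonic side of a prescribed sonic curve, and supersonic-sonic patches followed in \cite{HL2,HL3}. To our knowledge, neither a complete flow with a bounded pocket in such a duct nor an analogue of Morawetz's theorem has been obtained for these equations.

The purpose of this paper is to supply both. The governing system is
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
(\rho u)_x+(\rho v)_y=0,\\
(\rho u^2+p)_x+(\rho uv)_y=0,\\
(\rho uv)_x+(\rho v^2+p)_y=0,\\
(\rho uB)_x+(\rho vB)_y=0,
\end{array}\right.
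\qquad B=\frac{q^2}{2}+\frac{\gamma p}{(\gamma-1)\rho},
\end{equation}
where $\rho$ is the density, $(u,v)$ the velocity, $q=\sqrt{u^2+v^2}$, $p$ the pressure and $\gamma>1$. The Mach number is $M=q\sqrt{\rho/(\gamma p)}$. The inflow is a parallel flow $(\rho_\infty(y),u_\infty(y),0,p_\infty)$, $0\le y\le1$, where $\rho_\infty,u_\infty$ are smooth and positive and $p_\infty>0$ is constant. We assume that its Mach number satisfies
\begin{equation}\label{1.2}
M_\infty(y)<1,\qquad M_\infty'(y)<0,\qquad 0\le y\le 1 .
\end{equation}
The variations of velocity and entropy across the duct need not be small.

\begin{prob}\label{p1}
Given a compactly supported function $f\ge0$ and $\eps>0$, find a classical solution of \eqref{1.1} in the duct $f(\eps x)\le y\le1$ which is tangent to both walls and tends to the inflow as $x\to\pm\infty$.
\end{prob}

The inflow determines two heights. Let $\rho(p,y)$ and $q(p,y)$ be the density and speed of the gas that enters at height $y$, after an isentropic expansion to the pressure $p\le p_\infty$ with $B$ fixed. At a uniform pressure $p$ the stream occupies the width
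$$
\W(p)=\int_0^1\frac{\rho_\infty(y)u_\infty(y)}{\rho(p,y)q(p,y)}\,dy .
$$
The function $\W$ has a unique minimum point $p_c$, and the lowest streamline is sonic at a pressure $p_s\in(p_c,p_\infty)$; see Lemma \ref{l2.2}. The \emph{sonic height} and the \emph{choking height} are
$$
h_s=1-\W(p_s),\qquad h_c=1-\W(p_c),\qquad 0<h_s<h_c .
$$
If $0\le f<h_c$, the equation $\W(p_0(X))=1-f(X)$ defines a smooth function $p_0>p_c$. This is the approximation known in engineering as compound-compressible flow \cite{BHH}.

\begin{thm}\label{t1}
Assume \eqref{1.2}. Let $f\in C_c^\infty(\R)$ with $0\le f<h_c$, and let $I$ be any open set containing $\{X:\ f(X)=h_s,\ f'(X)\le0\}$. Let $k\ge2$ and $N\ge2$ be integers. Then for all sufficiently small $\eps>0$ there is a function $\eta_\eps$ with
$$
\operatorname{supp}\eta_\eps\subset I,\qquad \|\eta_\eps\|_{C^k}\le C\eps^N,
$$
such that Problem \ref{p1} for the wall $y=(f+\eta_\eps)(\eps x)$ has a $C^k$ solution with $\rho,p,u>0$. It satisfies $p=p_0(\eps x)+O(\eps^2)$ uniformly. Its supersonic region is bounded and meets each vertical line, if at all, in a segment starting at the lower wall. This region is non-empty if $\max f>h_s$.
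\end{thm}

For a bulge with a single hump, $I$ is an arbitrarily small interval around the point where the flow along the wall returns to subsonic speed. The second result shows that $\eta_\eps$ cannot in general be zero.

\begin{defn}\label{d1}
Consider a solution of \eqref{1.1} with $\rho,p,u>0$ in a closed region $x_1\le x\le x_2$ bounded below by a wall and above by another streamline. It has a \emph{regular pocket} with base $(x_-,x_+)$ if the following hold.

(i) $M<1$ on the two vertical sides and on the upper streamline.

(ii) On the wall, $M>1$ in $(x_-,x_+)$, $M<1$ outside $[x_-,x_+]$, and $dM/dx\ne0$ at $x_\pm$.

(iii) $\pa_nM<0$ wherever $M=1$, where $n=(-v,u)/q$.
\end{defn}

If $h_s$ is a regular value of $f$, the flow of Theorem \ref{t1} has one regular pocket for each component of $\{f>h_s\}$. Let $\mathcal P$ be the set of smooth functions $f\ge0$ supported in $[-1,1]$. With the $C^\infty$ topology it is a complete metric space.

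\begin{thm}\label{t2}
There is a residual set $\mathcal G\subset\mathcal P$ with the following property. If $f\in\mathcal G$ and $\eps>0$, then no $C^2$ solution of \eqref{1.1} tangent to the wall $y=f(\eps x)$ has a regular pocket whose base meets $(-1/\eps,1/\eps)$.
\end{thm}

Here $\eps$ need not be small, and nothing is assumed about the flow away from the pocket. In particular the set $\mathcal G$ does not depend on the inflow. The vorticity and entropy are free functions of one variable, yet no choice of them makes a generic bulge shock-free with a regular pocket.

\begin{rem}
Theorem \ref{t1} uses the variation of $M_\infty$ in an essential way. It does not cover a uniform inflow, for which $h_s=h_c$. The threshold for $\eps$ depends on $k$. We do not construct the flow with shocks that is expected past the uncorrected wall.
\end{rem}

There are three difficulties. First, vorticity rules out the hodograph method. We use the pressure and the flow slope as unknowns and the stream function as a coordinate. Differentiation along streamlines then never falls on the entropy or on the Bernoulli function, which is why Theorem \ref{t2} holds for all inflows at once. Second, the flow crosses the sonic curve in both directions. Kuz'min's estimates \cite{Ku} for the differentiated equations have a good sign where the flow accelerates and a bad sign where it decelerates. A multiplier transverse to the streamlines repairs the sign everywhere except at the downstream sonic point of the wall. There we let the wall yield to the pressure. This is a form of the oblique condition of \cite{Ku}, written so that the displaced wall rejoins the given one. Third, the multiplier must remain coercive on a large pocket and along the whole duct. We achieve this with a nonlocal term adapted to the unchoked state. The general technique is the multiplier method of Friedrichs \cite{F} and Morawetz \cite{M1}.

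The paper is arranged as follows. Section 2 contains the equations in Lagrangian coordinates and two basic identities. In Section 3 we build an approximate solution and reformulate the problem. The reformulated problem is solved in Section 4, and Theorem \ref{t1} is deduced in Section 5. Section 6 proves Theorem \ref{t2}.

\section{Basic identities in terms of the pressure and the flow slope}

\subsection{The Euler equations in Lagrangian coordinates}

Consider a classical solution with $\rho,p,u>0$ between two streamlines. After multiplying $\rho$ and $p$ by the same constant, the mass flux between them is one. Define $\psi\in[0,1]$ by $\psi_y=\rho u$, $\psi_x=-\rho v$. The entropy function $S=p\rho^{-\gamma}$ and $B$ depend only on $\psi$. Hence $\rho$, $q$, $M$ are functions of $(p,\psi)$, with $\rho_p=\rho/(\gamma p)$ and $q_p=-1/(\rho q)$. Put $\sigma=v/u$ and $U=(p,\sigma)$. Then
$$
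\tau:=\frac1{\rho u}=\frac{\sqrt{1+\sigma^2}}{\rho q},\qquad v=\frac{\sigma q}{\sqrt{1+\sigma^2}}
$$
are functions of $(U,\psi)$. In the coordinates $(X,\psi)$, where $X=\eps x$, conservation of mass and of vertical momentum read
\begin{equation}\label{2.1}
\tau_X-\eps^{-1}\sigma_\psi=0,\qquad v_X+\eps^{-1}p_\psi=0 .
\end{equation}
We compute
$$
a:=\tau_p=\frac{\sqrt{1+\sigma^2}\,(1-M^2)}{\rho^2q^3},\quad
d:=v_\sigma=\frac{q}{(1+\sigma^2)^{3/2}},\quad
e:=\tau_\sigma=-v_p=\frac{\sigma}{\rho q\sqrt{1+\sigma^2}} .
$$
So \eqref{2.1} is the symmetric system
\begin{equation}\label{2.2}
\A U_X+\eps^{-1}\J U_\psi=0,\qquad
\A=\frac{\pa F}{\pa U}=\begin{pmatrix}-a&-e\\-e&d\end{pmatrix},\quad
\J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad F=(-\tau,v).
\end{equation}
The flow is supersonic exactly where $a<0$. The normal derivative in Definition \ref{d1} is $\pa_n=\rho qD$, where $D=\pa_\psi-\eps e\pa_X$.

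We write $\Pi=\R\times(0,1)$. The symbol $\iint$ denotes integration over $\Pi$, and $\int_w$ denotes integration in $X$ along the wall $\psi=0$.

\begin{lem}\label{l2.1}
Let $Z=(P,\Sigma)\in H^1(\Pi)$ and $G=\A Z_X+\eps^{-1}\J Z_\psi$, where $a,d,e$ are any functions bounded in $C^1$. Let $b,c$ be bounded in $C^1$, with $b\Sigma=c=0$ on $\psi=1$. Then
\begin{align}
\iint bZ\cdot G&=\iint\Big[\tfrac12(ba)_XP^2-\tfrac12(bd)_X\Sigma^2+\big((be)_X-\eps^{-1}b_\psi\big)P\Sigma\Big]-\eps^{-1}\!\int_w bP\Sigma,\label{2.3}\\
\eps\iint c\,(d\Sigma,-aP)\cdot G&=\iint\Big[\tfrac12D^*(ca)P^2-\tfrac12D^*(cd)\Sigma^2+\eps(cad)_XP\Sigma\Big]+\tfrac12\int_wc(aP^2-d\Sigma^2),\label{2.4}
\end{align}
where $D^*h=h_\psi-\eps(eh)_X$.
\end{lem}

\begin{proof}
We have $Z\cdot G=\frac12(Z\cdot\A Z)_X-\frac12Z\cdot\A_XZ+\eps^{-1}(P\Sigma)_\psi$ and
$$
\eps(d\Sigma,-aP)\cdot G=-\eps ad(P\Sigma)_X+\tfrac12d\,D(\Sigma^2)-\tfrac12a\,D(P^2).
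$$
Multiply by $b$ and $c$ respectively and integrate by parts.
\end{proof}

\subsection{The hydrostatic flow}

Until the end of Section 5, $B(\psi)$ and $S(\psi)$ are those of the inflow. Then $\W(p)=\int_0^1(\rho q)^{-1}d\psi$.

\begin{lem}\label{l2.2}
The function $\W$ is strictly convex on $(0,p_\infty]$ and has a minimum at some $p_c\in(0,p_\infty)$. We have $M_p<0$, $M_\psi<0$ and $M(p_c,1)<1<M(p_c,0)$.
\end{lem}

\begin{proof}
The signs of $M_p$ and $M_\psi$ follow from \eqref{1.2} and
$$
1+\tfrac{\gamma-1}2M^2=\big(1+\tfrac{\gamma-1}2M_\infty^2\big)(p_\infty/p)^{(\gamma-1)/\gamma}.
$$
Next,
$$
\W'(p)=\int_0^1\frac{1-M^2}{\rho^2q^3}\,d\psi,\qquad
\W''(p)=\int_0^1\frac{(\gamma+1)M^2-3+3M^{-2}}{\gamma p\rho^2q^3}\,d\psi>0,
$$
because $2\sqrt{3(\gamma+1)}>3$. Also $\W'(p_\infty)>0$, and $\W\to\infty$ as $p\to0$. This gives $p_c$. Since $\W'(p_c)=0$, the function $1-M^2(p_c,\cdot)$ changes sign.
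\end{proof}

We call $(p_0(X),0)$ the hydrostatic flow. Let $a_0,d_0$ and $\A_0=\operatorname{diag}(-a_0,d_0)$ be the coefficients evaluated on it. They are independent of $X$ outside a compact set. By Lemma \ref{l2.2},
\begin{equation}\label{2.5}
\begin{gathered}
\bar a(X):=\int_0^1a_0\,d\psi=\W'(p_0)\ge\text{const}>0,\qquad a_0>0\ \text{ if }\psi=1\text{ or }f(X)=0,\\
a_{0\psi}>0\quad\text{and}\quad\operatorname{sgn}a_{0X}=-\operatorname{sgn}f'\qquad\text{on }\{a_0=0\}.
\end{gathered}
\end{equation}
On the wall, $a_0=0$ exactly when $f=h_s$.

\section{Reformulated problem in the $(X,\psi)$ plane}\label{s3}

\subsection{An approximate solution}

\begin{lem}\label{l3.1}
There is a smooth function $U^a=(p^a,\sigma^a)$, equal to $(p_\infty,0)$ for $X\notin\operatorname{supp}f$, with $\sigma^a=\eps f'$ on $\psi=0$ and $\sigma^a=0$ on $\psi=1$. In every Sobolev norm, $p^a-p_0=O(\eps^2)$, $\sigma^a=O(\eps)$, and the residuals
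$$
r_1=\tau(U^a)_X-\eps^{-1}\sigma^a_\psi,\quad r_2=v(U^a)_X+\eps^{-1}p^a_\psi,\quad r_3=\int_0^1\tau(U^a)\,d\psi-1+f
$$
are $O(\eps^N)$.
\end{lem}

\begin{proof}
Insert $p=\sum\eps^{2j}p_j$ and $\sigma=\sum\eps^{2j+1}\sigma_j$. Since $\tau$ is even and $v$ is odd in $\sigma$, we get $\tau=\sum\eps^{2j}\tau_j$ and $v=\sum\eps^{2j+1}v_j$. For $j\ge1$, both $\tau_j-a_0p_j$ and $v_{j-1}$ depend only on the $p_i,\sigma_i$ with $i<j$. As $\bar a>0$, we can solve successively
$$
\pa_\psi p_j=-\pa_Xv_{j-1},\quad \int_0^1\tau_j\,d\psi=0\quad(j\ge1),\qquad
\sigma_j=-\int_\psi^1\pa_X\tau_j\,d\psi'\quad(j\ge0).
$$
Since $\int_0^1\tau_0\,d\psi=1-f$, we have $\sigma_0(X,0)=f'$, while $\sigma_j(X,0)=0$ for $j\ge1$. Keep the terms with $j<N$.
\end{proof}

\subsection{The law for the wall}

Fix an integer $s\ge k+2$ and put $n=s+1$. Choose $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $\{f=h_s,\ f'\le0\}$. Set
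$$
\beta(X)=\beta_0\chi^{2n},\qquad \vartheta(X,\psi)=\frac1{\bar a}\int_\psi^1a_0\,d\psi' .
$$
The positive constants $\beta_0$ and $\Gamma$ (which appears below) will be fixed in Lemma \ref{l4.1}.

We seek $U=U^a+Z$ with $Z=(P,\Sigma)$. With $\widetilde v=v(U)-v(U^a)$, define
\begin{equation}\label{3.1}
\eta=-\eps\beta\int_0^1\vartheta\widetilde v\,d\psi,\qquad
m=\int_0^1a_0P\,d\psi,\qquad
\mm=\int_0^1\tau(U)\,d\psi-(1-f-\eta).
\end{equation}
Here $\eta$ will be the displacement of the wall. The quantity $\mm$ is the mismatch between the widths of the stream and of the duct, and $m$ is its main linear part. Define $h$ by
\begin{equation}\label{3.2}
\chi^{2n-1}h=\frac{\beta}{\bar a}(\mm-m)-\eps\beta\int_0^1\vartheta r_2\,d\psi+\eps\int_0^1(\beta\vartheta)_X\,\widetilde v\,d\psi ,
\end{equation}
where the explicit factor $\chi^{2n-1}$ is cancelled from each term on the right.

\begin{prob}\label{p3}
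Find a small $Z\in H^s(\Pi)$ such that $U=U^a+Z$ satisfies
\begin{gather}
\tau_X-\eps^{-1}\sigma_\psi=\Gamma a_0\mm,\qquad v_X+\eps^{-1}p_\psi=0\quad\text{in }\Pi,\label{3.3}\\
\Sigma=-\eps(\beta P+\chi^{2n-1}h)\ \text{ on }\psi=0,\qquad \Sigma=0\ \text{ on }\psi=1.\label{3.4}
\end{gather}
\end{prob}

The term with $\Gamma$ serves to make the linear estimate coercive. It vanishes on solutions, as we now show.

\begin{lem}\label{l3.2}
For a solution of Problem \ref{p3}, $\mm\equiv0$ and $\sigma=\eps(f+\eta)'$ on $\psi=0$.
\end{lem}

\begin{proof}
The second equation gives $\eps\widetilde v_X=-P_\psi-\eps r_2$. Also $\int_0^1\vartheta P_\psi\,d\psi=-P(X,0)+m/\bar a$. Differentiating $\eta$, we find
$$
\eta'=-\beta P(X,0)+\frac{\beta m}{\bar a}+\eps\beta\int_0^1\vartheta r_2\,d\psi-\eps\int_0^1(\beta\vartheta)_X\widetilde v\,d\psi .
$$
So \eqref{3.2} and \eqref{3.4} say that $\sigma(X,0)=\eps(f'+\eta'-\beta\mm/\bar a)$. Integrating the first equation of \eqref{3.3} in $\psi$ then gives
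$$
\mm'=(\Gamma\bar a+\beta/\bar a)\,\mm .
$$
The coefficient has a positive lower bound and $\mm$ is bounded, so $\mm=0$.
\end{proof}

\section{The existence theorem in the $(X,\psi)$ plane}

\begin{thm}\label{t4}
For suitable $\beta_0,\Gamma$ and all small $\eps$, Problem \ref{p3} has a solution with $\|Z\|_{H^s}\le C\eps^N$.
\end{thm}

\subsection{The linear problem}

Let $\A$ be a matrix of the form \eqref{2.2} whose entries are given functions on $\Pi$. For $\nu\ge1$ set
$$
\mathcal L_\nu Z=\A Z_X+\eps^{-1}\J Z_\psi+\nu\A_{0X}Z+\Gamma(a_0m,0),\qquad m=\int_0^1a_0P\,d\psi .
$$
An unmarked norm is an $L^2$ norm.

\begin{lem}\label{l4.1}
There are positive constants $\beta_0,\Gamma,\delta,\eps_0,C$ with the following property. Let $\eps\le\eps_0$, $\|\A-\A_0\|_{H^s}\le\delta$, $g\in H^s(\Pi)$ and $h\in H^s(\R)$. Then $\mathcal L_1Z=g$ has a solution satisfying \eqref{3.4} and
\begin{equation}\label{4.1}
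\|Z\|_{H^s}\le C(\|g\|_{H^s}+\|h\|_{H^s}).
\end{equation}
Moreover every $H^1$ solution satisfies $\|Z\|\le C(\|g\|+\|h\|)$.
\end{lem}

\begin{proof}
We prove estimates in Steps 1--3 and construct the solution in Step 4.

\medskip\noindent{\bf Step 1 (The multipliers).} Let $1\le\nu\le s+1$. Put $\hat c=L(1-\psi)(\psi+\chi^{2n})$. On the compact set $\{a_0=0\}$ we have
$$
\tfrac12(\hat ca_0)_\psi-(\nu-\tfrac12)a_{0X}=\tfrac12\hat ca_{0\psi}-(\nu-\tfrac12)a_{0X}.
$$
At a point of this set where $\hat c=0$ we have $\psi=0$ and $\chi=0$. There $f'>0$, so $a_{0X}<0$. By \eqref{2.5} and compactness, the expression is positive on $\{a_0=0\}$ when $L$ is large. We can then choose $\mu,\kappa>0$ such that
\begin{equation}\label{4.2}
\tfrac12(\hat ca_0)_\psi-(\nu-\tfrac12)a_{0X}+\mu a_0^2\ge2\kappa\quad\text{on }\overline\Pi,\quad\text{for all }\nu\in[1,s+1].
\end{equation}
Let $\omega(X)$ be smooth, with $\omega'$ compactly supported, $0\le\omega'\le1$, and $\omega'=1$ on $\operatorname{supp}f$. For a large constant $\Lambda$ put
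$$
b=\exp(-\Lambda\omega),\qquad c=b\hat c,\qquad \lambda=\Lambda b\,(1-\omega'/2),\qquad w=\lambda+\mu ba_0 .
$$
The function $b$ is bounded above and below by positive constants, and
\begin{equation}\label{4.3}
\lambda-\tfrac12b_X=\Lambda b,\qquad (\lambda+\tfrac12b_X)a_0=\Lambda b(1-\omega')a_0\ge0 .
\end{equation}

\noindent{\bf Step 2 (The basic estimate).} Let $t\ge0$, and let $Z\in H^1$ satisfy $\mathcal L_\nu Z+tZ=g$, with $\Sigma=-\eps(\beta P+\chi^nh)$ on $\psi=0$ and $\Sigma=0$ on $\psi=1$. We claim that
\begin{equation}\label{4.4}
\|Z\|\le C(\|g\|+\|h\|),
\end{equation}
with $C$ independent of $\eps,t,\nu$.

We need a third identity. Put $T=aP+e\Sigma$ and $V=d\Sigma-eP$, so that $\A Z=(-T,V)$. The equations become
$$
-T_X+\eps^{-1}\Sigma_\psi=\widetilde G_1,\qquad V_X+\eps^{-1}P_\psi=\widetilde G_2,\qquad \|\widetilde G\|\le\|g\|+C(1+t)\|Z\|.
$$
Define $Y$ by $Y_\psi=-\eps V$ and $\int_0^1a_0Y\,d\psi=0$. This is possible because $\bar a>0$. For each $X$,
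\begin{equation}\label{4.5}
\sup_\psi|Y|\le C_1\eps\|V(X,\cdot)\|,
\end{equation}
where $C_1$ depends only on $a_0$. We have $Y_{X\psi}=P_\psi-\eps\widetilde G_2$ and $\int_0^1a_0Y_X\,d\psi=-\int_0^1a_{0X}Y\,d\psi$. Hence
$$
\|Y_X-P+m/\bar a\|\le C\eps(\|\widetilde G\|+\|Z\|).
$$
Multiply the first equation by $wY$ and integrate by parts. Since $TP+\Sigma V=aP^2+d\Sigma^2$, we obtain
\begin{equation}\label{4.6}
\iint\Big[w(aP^2+d\Sigma^2)-\frac m{\bar a}\,wT-\eps^{-1}w_\psi\Sigma Y\Big]=O(\eps)\mathcal E,
\end{equation}
where
$$
\mathcal E=(1+t)\|Z\|^2+\int_w\chi^{2n}P^2+\|g\|^2+\|h\|^2 .
$$
The wall term $\eps^{-1}\int_ww\Sigma Y$ is included in the right side, by the boundary condition and \eqref{4.5}.

Now add \eqref{2.3}, \eqref{2.4} and \eqref{4.6}, with $G=g-\nu\A_{0X}Z-\Gamma(a_0m,0)-tZ$. The left side of \eqref{2.4} is $O(\eps)\mathcal E$. Since $H^s\subset C^1$, replacing $(a,d,e)$ by $(a_0,d_0,0)$ in the quadratic forms costs $O(\delta)\mathcal E$. The remaining terms are as follows.

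(a) The coefficient of $P^2$ is
$$
b\big[\tfrac12(\hat ca_0)_\psi-(\nu-\tfrac12)a_{0X}+\mu a_0^2\big]+(\lambda+\tfrac12b_X)a_0\ge2\kappa b,
$$
by \eqref{4.2} and \eqref{4.3}.

(b) The coefficient of $\Sigma^2$ is
$$
b\big[\Lambda d_0+(\nu-\tfrac12)d_{0X}+\mu a_0d_0-\tfrac12(\hat cd_0)_\psi\big].
$$
Since $w_\psi=\mu ba_{0\psi}$, \eqref{4.5} shows that the last term of \eqref{4.6} is at least $-C_2\iint b\Sigma^2-O(\delta)\mathcal E$, with $C_2$ independent of $\Lambda$. We fix $\Lambda$ so that these two contributions add up to at least $\iint b\Sigma^2-O(\delta)\mathcal E$.

(c) The terms containing $m$ are
$$
\int_\R\Big[\Gamma bm^2-\frac{\lambda m^2}{\bar a}-\frac{\mu bm}{\bar a}\int_0^1a_0^2P\,d\psi\Big]dX .
$$
We fix $\Gamma$ so large that this is at least $-\kappa\iint bP^2$.

(d) On the wall $\Sigma=O(\eps)(\chi^n|P|+|h|)$ and $c=Lb\chi^{2n}$. Up to $O(\eps)\mathcal E$, the wall terms are
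$$
\int_wb\big[(\beta_0+\tfrac12La_0)\chi^{2n}P^2+\chi^nhP\big].
$$
We fix $\beta_0=1+L\sup|a_0|$.

(e) The remaining terms are $t\iint b|Z|^2$ and the source $\iint bZ\cdot g$.

Altogether $\mathcal E\le C(\|g\|^2+\|h\|^2)+C(\eps+\delta)\mathcal E$. Choosing $\eps_0$ and $\delta$ last gives \eqref{4.4}.

\medskip\noindent{\bf Step 3 (Higher derivatives).} Let $Z\in H^{s+1}$ satisfy $\mathcal L_1Z+tZ=g$ and \eqref{3.4}. For $1\le j\le s$, the function $Z^{(j)}=\pa_X^jZ$ satisfies $\mathcal L_{j+1}Z^{(j)}+tZ^{(j)}=g_j$, where
$$
\|g_j\|\le\|g\|_{H^j}+C\|Z\|_{H^{j-1}}+C\delta\|Z\|_{H^j}.
$$
Indeed $\eps^{-1}\J\pa_\psi$ commutes with $\pa_X$. The top-order part of $[\pa_X^j,\A_0]Z_X$ is $j\A_{0X}Z^{(j)}$, and $[\pa_X^j,\A-\A_0]Z_X$ is bounded by the Sobolev product estimate.

Since $n=s+1$, all derivatives of $\chi^{2n}$ and $\chi^{2n-1}$ of order at most $s$ are $O(\chi^n)$. Hence $\Sigma^{(j)}=-\eps(\beta P^{(j)}+\chi^nh_j)$ on the wall. By the trace inequality,
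$$
\|h_j\|\le C\|h\|_{H^j}+C\|Z\|_{H^{j-1}}^{1/2}\|Z\|_{H^j}^{1/2}.
$$
Solving the equation for $Z_\psi$ gives
$$
\|Z_\psi\|_{H^{j-1}}\le C\eps\big(\|Z\|_{H^j}+(1+t)\|Z\|_{H^{j-1}}+\|g\|_{H^{j-1}}\big).
$$
Apply \eqref{4.4} to $Z^{(j)}$, decrease $\eps_0$ and $\delta$ if necessary, and use induction on $j$. We get
\begin{equation}\label{4.7}
\|Z\|_{H^s}\le C(1+t)^s(\|g\|_{H^s}+\|h\|_{H^s}).
\end{equation}

\noindent{\bf Step 4 (Existence).} Suppose first that $\A-\A_0$ is smooth with compact support, and that $h=0$. The system is symmetric, and the boundary is non-characteristic because $\J$ is invertible. The boundary conditions are maximal non-negative, because $-P\Sigma=\eps\beta P^2\ge0$ on $\psi=0$. We use the standard theorem on such systems \cite{F,LP,Ra}: for every integer $l\ge0$ and all sufficiently large $t$, the problem $\mathcal L_1Z+tZ=g\in H^l$ has a unique solution in $H^l$, and it depends continuously on $g$. The term with $\Gamma$ is a bounded operator of order zero and does not affect this statement.

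Let $\mathcal D$ be the space of all $Z\in H^s$ that satisfy the boundary conditions and $\mathcal L_1Z\in H^s$, with the graph norm. The theorem with $l=s$ and $l=s+1$ shows that $\mathcal D\cap H^{s+1}$ is dense in $\mathcal D$. So \eqref{4.7} holds on $\mathcal D$ for every $t\ge0$. The operator $\mathcal L_1+t:\mathcal D\to H^s$ is invertible for large $t$. By the method of continuity it is invertible for $t=0$.

For $h\in C_c^\infty$, subtract from $Z$ the smooth function $(0,-\eps(1-\psi)\chi^{2n-1}h)$. This gives a solution, and the same density argument gives \eqref{4.1}. General $\A$ and $h$ follow by approximation and weak compactness in $H^s$. The last assertion of the lemma is \eqref{4.4}.
\end{proof}

\subsection{The proof of Theorem \ref{t4}}

System \eqref{3.3} is $\mathcal L_1Z=g(Z)$ with $\A=\A(U^a+Z)$ and
$$
g(Z)=(r_1,-r_2)-\big[\A(U^a+Z)-\A(U^a)\big]U^a_X+\A_{0X}Z-\Gamma\big(a_0(\mm-m),0\big).
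$$
Since $\A=F_U$ and $F_{UU}$ is symmetric in its two arguments, the part of the second term that is linear in $Z$ equals $-\pa_X[\A(U^a)]Z=-\A_{0X}Z+O(\eps)Z$. By \eqref{3.1},
$$
\mm-m=r_3+\eta+\int_0^1\big[\tau(U^a+Z)-\tau(U^a)-a_0P\big]d\psi ,
$$
and the linear part of this expression is also $O(\eps)$. Neither $g(Z)$ nor the function $h(Z)$ in \eqref{3.2} contains derivatives of $Z$. Therefore, for small $Z$,
$$
\|g(Z)\|_{H^s}+\|h(Z)\|_{H^s}\le C\big(\eps^N+\eps\|Z\|_{H^s}+\|Z\|_{H^s}^2\big).
$$
On the ball $\mathcal B=\{\|Z\|_{H^s}\le C_*\eps^N\}$ we have $\|\A(U^a+Z)-\A_0\|_{H^s}\le C\eps\le\delta$. Let $\mathcal TZ$ be the solution given by Lemma \ref{l4.1} for this matrix and the data $g(Z),h(Z)$. If $C_*$ is large and $\eps$ is then small, $\mathcal T$ maps $\mathcal B$ into itself.

For $Z,Z'\in\mathcal B$, the difference $\mathcal TZ-\mathcal TZ'$ solves the linear problem with matrix $\A(U^a+Z)$ and data
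$$
g(Z)-g(Z')-\big[\A(U^a+Z)-\A(U^a+Z')\big](\mathcal TZ')_X,\qquad h(Z)-h(Z').
$$
Their $L^2$ norms are at most $C\eps\|Z-Z'\|$. So $\mathcal T$ is a contraction in $L^2$. The ball $\mathcal B$ is closed in $L^2$, hence $\mathcal T$ has a fixed point. \qed

\section{Existence of solutions in the original $(x,y)$ plane}

Let $U=U^a+Z$ be given by Theorem \ref{t4}, and let $\eta_\eps=\eta$. Since $s\ge k+2$, both are of class $C^k$. By \eqref{3.1}, $\eta$ is supported in $I$ and $\|\eta\|_{C^k}\le C\eps^N$. By Lemma \ref{l3.2}, $U$ solves \eqref{2.1}. Define
$$
x=X/\eps,\qquad y=f(X)+\eta(X)+\int_0^\psi\tau\,d\psi' .
$$
Then $y_\psi=\tau>0$. Lemma \ref{l3.2} and \eqref{2.1} give $y(X,1)=1$ and $\eps y_X=\sigma$. So this is a $C^k$ diffeomorphism of $\overline\Pi$ onto the duct, and the walls are streamlines.

Put $u=q/\sqrt{1+\sigma^2}$ and $v=\sigma u$. Then $\psi_y=\rho u$ and $\psi_x=-\rho v$, which gives conservation of mass. The energy equation holds because $B=B(\psi)$. The second equation of \eqref{2.1} is the vertical momentum equation. Since $B$ and $S$ are constant on streamlines, the component of the momentum equation along $(u,v)$ holds as well. As $u>0$, the horizontal momentum equation follows.

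Since $Z\in H^s$, it tends to zero uniformly as $|X|\to\infty$. So the solution tends to the inflow at both ends. Also $p=p_0+O(\eps^2)$ in $C^k(\overline\Pi)$. The Mach number is therefore $C^1$-close, in the variables $(X,\psi)$, to $M(p_0(X),\psi)$. In particular it is strictly decreasing in $\psi$. On the wall, $M(p_0(X),0)>1$ exactly when $f(X)>h_s$. This gives the assertions on the supersonic region and proves Theorem \ref{t1}. If $h_s$ is a regular value of $f$, the same closeness and $D=\pa_\psi+O(\eps)\pa_X$ give the conditions of Definition \ref{d1} around each component of $\{f>h_s\}$. \qed

\section{Non-existence for a generic bulge}

In this section $\eps$ is not small, and $B,S$ are arbitrary. A flow is a quadruple $(\eps,U,B,S)$ solving \eqref{2.1} on a rectangle $\mathcal R=[X_1,X_2]\times[0,1]$. We show that a regular pocket forces the wall to be as smooth at one point as the rest of the wall dictates.

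\subsection{A rigidity estimate for the wall}

\begin{prop}\label{p6}
Let $(\eps_j,U_j,B_j,S_j)$ be $C^2$ flows on $\mathcal R$, bounded in $C^2$. Suppose they converge in $C^1$ to a flow with $\eps>0$ that has a regular pocket, and let $X_0$ lie in its base. Let $k\ge3$, and suppose that
$$
\sigma_j=\eps_j(g_j+\phi_j)'\quad\text{on }\psi=0 .
$$
Here $g_j,\phi_j$ are smooth, $g_j$ is bounded in $C^{k+2}$, and $\phi_j$ is supported in $|X-X_0|\le\ell_j$, with $\ell_j\to0$. Then $\phi_j^{(k+1)}$ is bounded in $L^2$.
\end{prop}

\begin{proof}
We multiply $F$ by $\eps_j$, so that \eqref{2.2} and Lemma \ref{l2.1} are used with $\eps=1$. Let $K=\{a\le0\}$ for the limit flow, and let $(X_-,X_+)$ be the base of its pocket. Then
\begin{equation}\label{6.1}
Da>0\ \text{ on }\{a=0\},\qquad a_X(X_-,0)<0<a_X(X_+,0).
\end{equation}
Choose rectangles $\mathcal R=\mathcal R_2\supset\mathcal R_3\supset\dots\supset\mathcal R_k$ resting on the wall. Each contains $K$ in its relative interior and stays away from the top and the vertical sides of the previous one. We prove by induction on $i=3,\dots,k$ that $\pa_X^iU_j$ is bounded in $L^2(\mathcal R_i)$ and that $\phi_j^{(i+1)}$ is bounded in $L^2$. Fix $i$ and put $\nu=i+1\ge4$. We write $O(1)$ for functions bounded in $L^2$, uniformly in $j$ and in the parameter $\delta$ below.

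\medskip\noindent{\bf Step 1 (The regularized equation).} Drop the index $j$ and put $Z'=\pa_X^{i-1}U$. Differentiating $F_X+\J U_\psi=0$ gives
\begin{equation}\label{6.2}
\A Z'_X+\J Z'_\psi+i\A_XZ'=G' .
\end{equation}
Here $G'$ is a sum of products of $X$-derivatives of $U$, with bounded coefficients. Each factor has order at most $i-2$, and the total order is $i$. No derivative of $B$ or $S$ occurs.

By the induction hypothesis and the equation, $\pa_X^lU$ is bounded in $H^1(\mathcal R_{i-1})$ for $l\le i-2$, hence in every $L^r$ with $r<\infty$. In $G'_X$, a factor of order $i-1$ is multiplied only by factors of order at most two, which are bounded. So $G'$ and $G'_X$ are $O(1)$.

Let $R=(1+\delta\pa_X)^{-1}$ for $\delta>0$. On $L^2$ we have $\|R\|\le1$ and $\|1-R\|\le1$. For a Lipschitz function $\varphi$ we have $[R,\varphi]=-\delta R\varphi_XR$. Let $\zeta_2(X)$ be a cut-off supported in the base of $\mathcal R_{i-1}$ and equal to one near the base of $\mathcal R_i$. Put
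$$
Y=(Y_1,Y_2)=R(\zeta_2Z'),\qquad Z=(P,\Sigma)=Y_X .
$$
Then $Y$ and $\delta Z=\zeta_2Z'-Y$ are $O(1)$. In particular, commuting $R$ with a Lipschitz weight in a term linear in $Z$ produces an error $O(1)$.

The following equations hold on any compact set inside the region where $\zeta_2=1$. There the terms containing $\zeta_2'$ are harmless, because the kernel of $R$ decays like $\exp(-|X|/\delta)$. Differentiate \eqref{6.2} once more, substitute $Z'_X=Z+\delta Z_X$, and apply $R$. Since $\A_{XX}$ is bounded and $R\delta\pa_X=1-R$, we get
\begin{equation}\label{6.3}
\A Z_X+\J Z_\psi+\nu\A_XZ=(1-R)(\A_XZ)+O(1).
\end{equation}
Applying $R$ to \eqref{6.2} itself gives $\J Y_\psi=-\A Z+O(1)$. Hence $Y\in H^1$ and
\begin{equation}\label{6.4}
Y_{1X}Y_{2\psi}-Y_{1\psi}Y_{2X}=\mathcal N(Z)+O(1)\cdot Z,\qquad \mathcal N(Z):=aP^2+d\Sigma^2 .
\end{equation}
On the wall, once $\delta$ is small in terms of $j$,
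\begin{equation}\label{6.5}
\Sigma=\Sigma^\flat+\Sigma^\sharp,\qquad \Sigma^\sharp=\eps_j\phi_j^{(i+1)},\qquad \|\Sigma^\flat\|_{H^1}\le C .
\end{equation}
Since $Z$ and the right side of \eqref{6.3} lie in $L^2$, Lemma \ref{l2.1} applies to $Z$ after mollification in $X$, by Friedrichs' lemma.

\medskip\noindent{\bf Step 2 (The multipliers).} These are built from the limit flow. By \eqref{6.1}, an integral curve of $-D$ that starts in $K$ stays in $K$ until it reaches the wall. So near $K$ there is a $C^1$ function $\xi$ with
$$
D\xi=0,\qquad \xi(X,0)=X-X_0,\qquad \xi_X>0 .
$$
Let $\zeta$ be a cut-off equal to one near $K$ and supported in $\mathcal R_i$ and in the domain of $\xi$. Put
$$
E=\zeta^2\cosh\Lambda\xi,\qquad b=-\zeta^2\sinh\Lambda\xi,\qquad c=E\hat c,\qquad \hat c=L\psi\,\theta(a).
$$
Here $\theta$ is a cut-off equal to one near zero, and $L,\theta,\Lambda$ are chosen below. Write $\mathbf MZ=bZ+c(d\Sigma,-aP)$. Let $\mathcal Q(Z)$ be the sum of the interior integrands on the right of \eqref{2.3} and \eqref{2.4}, plus $\nu\mathbf MZ\cdot\A_XZ$. As $c=0$ on the wall, \eqref{6.3} gives
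\begin{equation}\label{6.6}
\iint\mathcal Q(Z)=\iint\mathbf MZ\cdot\big[(1-R)(\A_XZ)+O(1)\big]+\int_wbP\Sigma .
\end{equation}

Consider the products in $\mathbf MZ\cdot(1-R)(\A_XZ)$. All of them contain a factor $\Sigma$ or $aP$, except $-bP(1-R)(a_XP)$. For this one we use the Cauchy--Schwarz inequality with a smooth weight $\varpi$ such that $|a_X|<\varpi<|a_X|+\kappa/2$. Since $|b|\le E$ and $\|1-R\|\le1$, its integral is at most $\frac12\iint E(\varpi+a_X^2/\varpi)P^2$, up to commutators. Hence, for every $\kappa>0$,
\begin{equation}\label{6.7}
\Big|\iint\mathbf MZ\cdot(1-R)(\A_XZ)\Big|\le\iint\mathcal Q_1(Z)+C(1+\|\zeta Z\|),
\end{equation}
where $\mathcal Q_1=E\big[(|a_X|+\kappa)P^2+C_\kappa(\Sigma^2+a^2P^2)\big]$ and $C_\kappa$ is independent of $\Lambda$.

We claim that the constants can be chosen so that
\begin{equation}\label{6.8}
\mathcal Q(Z)>\mathcal Q_1(Z)\quad\text{whenever }\mathcal N(Z)=0\text{ and }Z\ne0 .
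\end{equation}
Such vectors exist only over $K$, where $\zeta=1$. There $Db=DE=0$, $b_X=-\Lambda\xi_XE$ and $|E_X|\le\Lambda\xi_XE$. If $\mathcal N(Z)=0$, then $|a|P^2=d\Sigma^2$. So the terms of $\mathcal Q$ that contain the factor $\Lambda$ satisfy
$$
\tfrac12\Lambda\xi_XE(d\Sigma^2-aP^2)+E_X\hat c\,adP\Sigma\ge\Lambda\xi_XE\,d\Sigma^2\big(1-\hat c\sqrt{|a|d}\big).
$$
Provided that $\hat c\sqrt{|a|d}\le\frac12$, we obtain
\begin{equation}\label{6.9}
\frac{\mathcal Q-\mathcal Q_1}{E}\ge\Big[\tfrac12\hat c\,Da-(\nu-\tfrac12)\frac bE\,a_X-|a_X|-\kappa\Big]P^2+\tfrac12\Lambda\xi_Xd\Sigma^2-C(|P\Sigma|+\Sigma^2),
\end{equation}
with $C$ independent of $\Lambda$.

Near the two points $(X_\pm,0)$ and for large $\Lambda$, \eqref{6.1} gives $-ba_X/E\ge|a_X|/2$. The bracket in \eqref{6.9} is then at least $\frac34|a_X|-\kappa$, which is positive if $\kappa$ is small. On the rest of the sonic curve $\psi$ is bounded below, and the bracket is positive if $L$ is large. Next we shrink the support of $\theta$ so that $\hat c\sqrt{|a|d}\le\frac12$. The bracket now has a positive lower bound on a neighbourhood of the sonic curve, uniformly for large $\Lambda$. On the rest of $K$ we have $|P|\le C|\Sigma|$. Taking $\Lambda$ large proves \eqref{6.8}.

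By \eqref{6.8}, at each point some form $\mathcal Q-\mathcal Q_1+\widetilde w\mathcal N$ is positive definite. This is Finsler's lemma, and here it is immediate. If $a\ge0$, take $\widetilde w$ large. If $a<0$, use coordinates in which $\mathcal N$ is the product of the two variables, and cancel the mixed term. A partition of unity makes $\widetilde w$ smooth.

Let $\zeta_1$ be a cut-off equal to one on $\mathcal R_i$, supported where $\zeta_2=1$ and below the top of $\mathcal R_{i-1}$. Put $w=\zeta_1^2\widetilde w$. Then
\begin{equation}\label{6.10}
\mathcal Q-\mathcal Q_1+w\mathcal N\ge\kappa_0\zeta_1^2|Z|^2\qquad\text{for some }\kappa_0>0 .
\end{equation}
The forms depend continuously on $(a,d,e)$ in $C^1$. So, with the same $b,c,w$, \eqref{6.10} holds for the $j$-th flow when $j$ is large.

\medskip\noindent{\bf Step 3 (The estimate).} Put $H=1+\|\zeta_1Z\|$. Multiply \eqref{6.4} by $w$ and integrate the Jacobian by parts. Since $|\nabla w|\le C\zeta_1$,
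$$
\Big|\iint w\mathcal N\Big|\le CH+\Big|\int_wwY_1\Sigma\Big| .
$$
Together with \eqref{6.6}, \eqref{6.7} and \eqref{6.10}, this gives
\begin{equation}\label{6.11}
H^2\le CH+C\Big|\int_wbP\Sigma\Big|+C\Big|\int_wwY_1\Sigma\Big| .
\end{equation}

We need two trace bounds. Since $Y=O(1)$ and $Y_\psi=-\J\A Z+O(1)$, we have $\int_w\zeta_1^2Y_1^2\le CH$. Next, apply \eqref{2.4} with $c$ replaced by a cut-off supported near $(X_0,0)$, where $a<0$. The wall form $aP^2-d\Sigma^2$ is definite there. So on a fixed wall interval $I_0$ around $X_0$,
$$
\|Z\|_{L^2(I_0)}\le CH,\qquad\text{and hence}\qquad \|\Sigma^\sharp\|\le CH .
$$
The last integral in \eqref{6.11} is therefore at most $CH^{3/2}$. For the other one, use \eqref{6.5} and $P=Y_{1X}$. Since $b(X_0,0)=0$, we have $|b|\le C\ell_j$ on the support of $\Sigma^\sharp$. Thus
$$
\Big|\int_wbP\Sigma\Big|\le\Big|\int_w(b\Sigma^\flat)_XY_1\Big|+C\ell_j\|P\|_{L^2(I_0)}\|\Sigma^\sharp\|\le CH^{1/2}+C\ell_jH^2 .
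$$
As $\ell_j\to0$, \eqref{6.11} shows that $H\le C$ for large $j$. So $\Sigma^\sharp$ is bounded in $L^2$. Letting $\delta\to0$, we see that $\pa_X^iU_j$ is bounded in $L^2(\mathcal R_i)$. This completes the induction.
\end{proof}

\subsection{The proof of Theorem \ref{t2}}

Fix rational numbers $X_1<X_0<X_2$ with $|X_0|<1$. Let $\mathcal O$ be the set of quadruples $(\eps,U,B,S)\in(0,\infty)\times C^1(\mathcal R)$ that have $p,S,q^2>0$, satisfy the conditions of Definition \ref{d1}, and have $X_0$ in their base. This is an open subset of a separable normed space. It is therefore a countable union of closed balls $\mathcal C\subset\mathcal O$.

For such a ball and an integer $l$, let $\mathcal P(\mathcal C,l)$ be the set of $f\in\mathcal P$ for which $\mathcal C$ contains a $C^2$ flow of norm at most $l$ with $\sigma=\eps f'$ on the wall. Suppose that, for some $\eps$, the wall $y=f(\eps x)$ carries a $C^2$ solution with a regular pocket whose base meets $(-1/\eps,1/\eps)$. Shrinking the region slightly, we may take $X_1,X_2$ rational. So $f$ belongs to one of these countably many sets. It suffices to show that each of them is nowhere dense.

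Suppose that $\mathcal P(\mathcal C,l)$ is dense in a non-empty open set. This open set contains $\{\tilde f\in\mathcal P:\|\tilde f-f\|_{C^k}<r\}$ for some $f\in\mathcal P$, $k\ge3$ and $r>0$. Take a non-zero function $\phi\ge0$ in $C_c^\infty(-1,1)$ and a sequence $\ell_j\to0$. Put
$$
\phi_j(X)=\ell_j^{\,k+1/4}\,\phi\big((X-X_0)/\ell_j\big).
$$
Then $\|\phi_j\|_{C^k}\to0$, while $\|\phi_j^{(k+1)}\|_{L^2}=\ell_j^{-1/4}\|\phi^{(k+1)}\|_{L^2}\to\infty$.

For large $j$, the function $f+\phi_j$ lies in the open set. By density there is $f_j\in\mathcal P(\mathcal C,l)$ with $\|f_j-f-\phi_j\|_{C^{k+2}}\le1$. The corresponding flows are bounded in $C^2$. So a subsequence converges in $C^1$ to a flow in $\mathcal C$. Proposition \ref{p6} with $g_j=f_j-\phi_j$ shows that $\phi_j^{(k+1)}$ is bounded in $L^2$, a contradiction.

We take for $\mathcal G$ the complement of the union of all the sets $\mathcal P(\mathcal C,l)$. \qed

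\end{document}
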